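\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\bJ}{\mathbf J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\Large\bf General Relativity and Perfect Fluids:}\\[0.5cm]
{\large\bf Nondiffeomorphic Admissible Solutions to the Cauchy Problem\\
with Freely Prescribed Scalar Curvature}\\[1.2cm]
{\large\bf Abstract}
\end{center}

It is proved that the scalar curvature of a self-gravitating perfect fluid can
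be a free function in the Cauchy problem, although particle number is conserved
and the second law holds. Arbitrarily near the data of any smooth solution with
a closed orientable Cauchy surface there are data for which the energy density,
the pressure and the particle density may be continued, for a short time, as
arbitrary Lipschitz functions. Each continuation is realized by a metric of
class $C^{2,1/80}$ and a H\"older continuous velocity, so the Einstein equation
holds at every point. For every causal equation of state, dust and radiation
included, this gives a continuum of pairwise nondiffeomorphic admissible
solutions with the same data.

\newpage

\section*{Introduction}

Smooth Cauchy data determine a smooth solution of the Einstein equation up to a
diffeomorphism. This is classical in vacuum \cite{FB,CBG} and for a perfect
fluid \cite{CB,Dis}. Mashkevich \cite{Mash} asserted that it fails in the
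presence of matter. He proposed to impose a condition $R=f$ on the scalar
curvature, with $f$ arbitrary, and observed that functions $f$ with different
ranges would give nondiffeomorphic solutions. He did not prove that these
solutions exist, and in the smooth class the uniqueness theorem rules them out.

For a nonrelativistic fluid, uniqueness is known to fail at low regularity.
Bounded entropy solutions with common data were constructed by De Lellis and
Sz\'ekelyhidi \cite{DS} and by Chiodaroli \cite{Chi}. The work closest to ours
is that of Giri and Kwon \cite{GK}, which builds on \cite{Ise,DK}. They obtained
infinitely many isentropic entropy solutions with the same data, a common smooth
density, and momentum of any H\"older exponent below $1/7$. Mao and Qu \cite{MQ}
reached every exponent below $1/3$ without the entropy condition. With gravity,
weak solutions have been studied under symmetry assumptions \cite{LR}, but we
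know of no published counterpart of the result of \cite{GK}.

In this paper, we prove such a counterpart, in a form that also makes the
condition $R=f$ a true freedom. No symmetry is assumed. The metrics are twice
continuously differentiable and there are no shocks. The results are these.
\begin{itemize}
\item The data of any smooth solution are a limit of data for which the three
scalars $\rho,p,n$ may be continued as \emph{arbitrary} Lipschitz functions,
with exact conservation of particle number (Theorem 2). In particular, the
solutions issuing from one datum need not share their density.
\item For every causal equation of state, these data have a continuum of
pairwise nondiffeomorphic solutions that obey the second law. In the isentropic
case entropy is conserved exactly (Theorem 3).
\item For the smooth data themselves, if only the Einstein equation is imposed,
one inequality on the initial surface decides which smooth $\rho,p$ can be
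prescribed, apart from the borderline case (Theorem 1).
\end{itemize}
The results are local in time, and the exponent $1/80$ is not optimized. They
make no claim about smooth solutions or about the scalar field considered in
\cite{Mash}.

The proof is an iteration of Nash type \cite{Nash}. We borrow the tubular
(Mikado) flows of \cite{DaS}, the use of cubic moments from \cite{Ise}, the
separation of tubes by shifts from \cite{DK}, and the conic solution operators
of \cite{OT,MT}. Three further points are needed here. First, the oscillating
stress of a relativistic tube is transverse and traceless, so it is the leading
Ricci curvature of an explicit perturbation of the metric. No evolution equation
has to be solved. Second, conservation of particle number requires matching a
quartic moment as well. Third, the scalar curvature is restored exactly at each
step, and the whole construction at time $t$ uses only the past of $t$. This
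last property lets different continuations share their Cauchy data.

\section{The problem of uniqueness for a self-gravitating fluid}

This section fixes the notion of a solution, the invariants that distinguish
solutions, and the notation.

\subsection{The Einstein equation and admissibility}

Let $\Sigma$ be a closed connected oriented 3-manifold and
$M_T=[0,T]\times\Sigma$. We identify $\Sigma$ with $\{t=0\}$. Metrics have
signature $(-+++)$, spacelike slices $t={\rm const}$, and $t$ increasing to the
future. By compactness every slice is a Cauchy surface. We identify vectors and
covectors by the metric, and write $X^\circ=X-\frac14(\tr X)g$.

A \emph{solution} consists of a $C^2$ metric $g$, a continuous future unit
vector field $u$, and continuous functions $\rho,p$ such that, at every point,
\begin{equation}\label{ein}
G[g]+\Lambda g=\cT:=W\,u\otimes u+p\,g,\qquad W:=\rho+p>0 .
\end{equation}
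Equivalently,
\begin{equation}\label{ein2}
\Ric[g]^\circ=W(u\otimes u)^\circ,\qquad R[g]=f:=\rho-3p+4\Lambda .
\end{equation}
The Euler equations $\nabla\cdot\cT=0$ follow in the sense of distributions, by
approximating $g$ in $C^2$ by smooth metrics.

A \emph{causal equation of state} is a smooth function $\rho(n,s)$ of the
particle density $n>0$ and the specific entropy $s$, defined on an open set,
with
\begin{equation}\label{eos}
p=n\,\partial_n\rho-\rho,\qquad \partial_n\rho>0,\qquad
\partial_np\le\partial_n\rho .
\end{equation}
Dust ($\rho=n$), radiation ($\rho=n^{4/3}$) and the stiff fluid ($\rho=n^2$) are
examples. A solution obeying an equation of state is \emph{admissible} if, in
the sense of distributions,
\begin{equation}\label{adm}
\nabla\cdot(nu)=0,\qquad \nabla\cdot(nsu)\ge0 .
\end{equation}

\subsection{Cauchy data and invariants}

Two solutions have \emph{the same Cauchy data} on a slice if $g$, its first
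derivatives, $u$ and the fluid scalars agree there. Thus the lapse and the shift
agree as well as the geometric data.

Let $F$ be a $C^2$ diffeomorphism with $F^*\bar g=g$. By the transformation law
of the Christoffel symbols, $F$ is $C^3$, so $F^*\bar\cT=\cT$. The eigenvalues of
$\cT$ are $-\rho$, with timelike eigenvector, and $p$. Hence
$\bar\rho\circ F=\rho$, and so
\begin{equation}\label{inv1}
{\rm ran}\,\bar\rho={\rm ran}\,\rho,\qquad {\rm ran}\,\bar R={\rm ran}\,R .
\end{equation}
Suppose instead that $F$ is defined only near $\Sigma$ and fixes $\Sigma$
pointwise. It then preserves the future unit normal $N$. If the densities are
$C^1$, it follows that
\begin{equation}\label{inv2}
N\bar\rho=N\rho\quad\text{on }\Sigma .
\end{equation}

\subsection{The scalar curvature condition}

In \cite{Mash}, the conditions $g_{0j}=0$ and $R=f$ are added to the six
evolution equations, and the result is regarded as a system for $\ddot g_{ij}$
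and $\dot g_{00}$. But these seven derivatives enter formulas (2.5.5) and
(2.5.10) of that paper only through the six combinations
$\ddot g_{ij}-\frac12g^{00}\dot g_{ij}\dot g_{00}$. The system cannot be solved
for them, so the count does not give existence. Below, the freedom in $f$ has a
different source, the energy carried by small-scale oscillations of $u$.

\subsection{Norms and nonanticipating constructions}

Put $\alpha=1/80$. H\"older norms $\|\cdot\|_{m,\theta}$ and
$\|\cdot\|_\theta=\|\cdot\|_{0,\theta}$ refer to a fixed finite atlas of product
charts. The space $C_0^{m,\theta}(M_T)$ consists of the fields whose derivatives
of order at most $m$ vanish on $\Sigma$. Uniformly in $T\le1$,
\begin{equation}\label{small}
\|h\|_{1,1/2}\le C\|h\|_{C^2}\le CT^\alpha\|h\|_{2,\alpha}\quad
(h\in C_0^{2,\alpha}),
\end{equation}
\begin{equation}\label{interp}
\|\phi\|_\alpha\le C\|\phi\|_{C^0}^{1-2\alpha}\|\phi\|_{1/2}^{2\alpha}.
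\end{equation}
A construction is \emph{nonanticipating} if restricting its input to a shorter
slab $M_\tau$ has the effect of restricting its output to $M_\tau$.

\section{The scalar curvature and the moments of tubes}

Two tools are prepared here. One adjusts the scalar curvature without changing
the past. The other produces oscillations with prescribed averages.

\subsection{A correction of the scalar curvature}

\begin{lemma}\label{L1}
Let $g_*$ be a smooth metric on a slab. There are $T_*>0$ and $C$, depending
only on $g_*$, with the following property. Let $T\le T_*$,
$g-g_*\in C_0^{2,1/2}(M_T)$ and $f-R[g_*]\in C_0^{0,1/2}(M_T)$, with
$\|g-g_*\|_{2,\alpha}\le1$ and $\|f-R[g]\|_\alpha\le1$. Then there is a metric
$\Pi(g,f)\in g_*+C_0^{2,1/2}$ with scalar curvature $f$, and
\begin{align}
\|\Pi(g,f)-g\|_{2,\alpha}&\le C\|f-R[g]\|_\alpha,\label{pi1}\\
\|\Pi(g,f)\|_{2,1/2}&\le C(1+\|g\|_{2,1/2}+\|f\|_{1/2}).\label{pi2}
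\end{align}
The map $\Pi$ is nonanticipating. In particular, $\Pi(g,f)=g$ on $M_\tau$ if
$R[g]=f$ there.
\end{lemma}

\begin{proof}
Take a smooth function $\varpi$ on the Euclidean unit sphere of $\mathbb R^4$,
with integral one and support in $\{x^0>|\vec x|\}$. Put
\[
Q^{\mu\nu}(x)=x^\mu x^\nu|x|^{-4}\varpi(x/|x|).
\]
Then $\partial_\nu Q^{\mu\nu}=x^\mu|x|^{-4}\varpi$, and
$\partial_\mu\partial_\nu Q^{\mu\nu}$ is the Dirac measure. The kernel is smooth
off the origin and homogeneous of degree $-2$. Convolution with such a kernel
maps $C^\theta$ functions supported in a fixed ball boundedly into
$C^{2,\theta}$ of any fixed ball, for $0<\theta<1$ \cite[Ch.~VI]{Stein}.

Let $(\vartheta_i)$ be a partition of unity on $\Sigma$ subordinate to the
atlas. For $\phi\in C_0^{0,\theta}(M_T)$, put $\pi_i=Q*(\vartheta_i\phi)$ in the
$i$th chart. Here $\phi$ is extended by zero for $t<0$, and by $\phi(T,\cdot)$
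times a fixed cutoff for $t>T$. By the support of $Q$, the extension beyond $T$
does not affect $\pi_i$ on $M_T$, and for small $T$ the support of $\pi_i$ stays
inside the chart. Regard $\pi_i$ as a contravariant tensor and put
\[
\pi=\sum_i\pi_i,\qquad \cP\phi=\pi-\tfrac13(\tr\pi)g_*,
\]
with indices moved by $g_*$. The operator $\cP$ is nonanticipating. It is
bounded from $C_0^{0,\theta}$ to $C_0^{2,\theta}$ for $\theta=\alpha,\frac12$,
uniformly in $T$. The linearized scalar curvature is
\[
DR[g_*]h=\nabla_\mu\nabla_\nu(h^{\mu\nu}-g_*^{\mu\nu}\tr h)-\Ric^{\mu\nu}h_{\mu\nu},
\]
and $h=\cP\phi$ satisfies $h-(\tr h)g_*=\pi$. Therefore $DR[g_*]\cP\phi-\phi$
involves at most first derivatives of the $\pi_i$.

Put $\cN(\phi)=R[g+\cP\phi]-R[g]-\phi$, for $\|\phi\|_\alpha\le2$. All the
metrics that occur are within $CT^\alpha$ of $g_*$ in $C^2$, by \eqref{small}.
The scalar curvature is affine in second derivatives, with coefficients
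depending only on the metric. Hence the coefficients of the second order part of
$DR$ at these metrics differ from those at $g_*$ by $O(T^\alpha)$ in $C^1$. The
lower order coefficients are bounded in $C^\alpha$, and by
$C(1+\|g\|_{2,1/2}+\|\phi\|_{1/2})$ in $C^{1/2}$. Integrating $DR$ along
segments and using \eqref{small} for the lower order terms, we get
\begin{align*}
\|\cN(\phi)-\cN(\phi')\|_\alpha&\le CT^\alpha\|\phi-\phi'\|_\alpha,\\
\|\cN(\phi)\|_{1/2}&\le CT^\alpha\|\phi\|_{1/2}+C(1+\|g\|_{2,1/2}).
\end{align*}
Choose $T_*$ with $CT_*^\alpha\le\frac12$. The iterates of
$\phi\mapsto f-R[g]-\cN(\phi)$, starting from zero, converge in $C^\alpha$ to a
fixed point with $\|\phi\|_\alpha\le2\|f-R[g]\|_\alpha$. In $C^{1/2}$ they stay
bounded by the right side of \eqref{pi2}. Each iterate is nonanticipating. Put
$\Pi(g,f)=g+\cP\phi$.
\end{proof}

\subsection{Patches}

Fix a Riemannian metric on $\Sigma$. For small $r$, take a maximal $r$-separated
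set of points $y\in\Sigma$, and smooth functions $\chi_y\ge0$ supported in the
balls $B(y,2r)$, with $\sum\chi_y^2=1$. Take $0\le\chi\in C_c^\infty((0,2))$
with $\sum_{l\in\mathbb Z}\chi(\cdot-l)^2=1$. For $j=(l,y)$ put
\[
\chi_j=\chi(t/r-l)\chi_y,\qquad t_j=lr,\qquad x_j=(t_j,y).
\]
The support of $\chi_j$ is the $j$th \emph{patch}, and $x_j$ is its \emph{base
point}. With the usual choices, $|\partial^m\chi_j|\le C_mr^{-m}$, and each
patch meets at most $m_*$ patches, itself included, where $m_*$ depends only on
$\Sigma$. Note that $t_j<t<t_j+2r$ on the patch, so the base point comes
earlier. To each patch we attach a product chart containing $B(y,10r)$.

\subsection{Tubes}

Let $k$ range over the twelve unit vectors obtained from $(\pm1,\pm1,0)/\sqrt2$
by permuting coordinates. The tensors $k\otimes k$ span the symmetric $3\times3$
matrices, and $\sum_kk\otimes k=4I$. Let
$\ell_k\subset\mathbb T^3=\mathbb R^3/\mathbb Z^3$ be the closed geodesic
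through $0$ in the direction $k$. Each set $\ell_k-\ell_{k'}$ is a subtorus of
dimension at most two. We can therefore fix $0<\varepsilon<1/100$ so that
\begin{equation}\label{eps}
24\,m_*\,\bigl|\{Y:{\rm dist}(Y,\ell_k-\ell_{k'})\le3\sqrt\varepsilon\}\bigr|<1
\quad\text{for all }k,k' .
\end{equation}

Fix a smooth radial function $\psi$ with compact support in the open unit disc,
such that $\int\psi=0$, $\int\psi^2=1$ and $I_3:=\int\psi^3\ne0$. Put
$I_4=\int\psi^4$, $\kappa=6I_4\varepsilon$ and $c_*=2\sqrt{m_*}$. There are 24
\emph{types} $i=(k_i,c_i)$, with $c_i\in\{1,c_*\}$. The tube of type $i$ with
amplitude $\sigma$ and weight $\omega\in(0,\varepsilon]$ is
\begin{equation}\label{tube}
w_i(Y;\sigma,\omega)=\sigma c_i\,\psi\bigl({\rm dist}(Y,\ell_{k_i})/\sqrt\omega\bigr).
\end{equation}
It is smooth, constant along $k_i$, and has mean zero. Write $\av{\cdot}$ for
the mean over $\mathbb T^3$, and put $z=\sqrt{1+w^2}-1$. The \emph{moments} of a
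tube $w$ with direction $k$ are
\[
\mathbf m(w,k)=\bigl(\av{w^2}\,k\otimes k,\ 2\av{wz}\,k,\ 4\av{z^2}\bigr)
\in{\rm Sym}_3\oplus\mathbb R^3\oplus\mathbb R=\mathbb R^{10}.
\]
Let $\Theta_\sigma$ multiply these three blocks by $\sigma^2,\sigma^3,\sigma^4$.

\begin{lemma}\label{L2}
There is $c_0>0$ with the following property. Let $0\le\sigma\le c_0$, let
$X\in\mathbb R^{10}$ with $|X|\le c_0$, and let
$\chi_1,\dots,\chi_{m_*}\ge0$ with $\sum\chi_j^2=1$. There are weights
$\omega_i\in[c_0,\varepsilon]$, smooth in $(\sigma,\chi,X)$ and symmetric in the
$\chi_j$, such that
\begin{equation}\label{mom}
\sum_{i,j}\mathbf m\bigl(w_i(\cdot\,;\sigma\chi_j,\omega_i),k_i\bigr)
=\Theta_\sigma\bigl((\varepsilon I,0,\kappa)+X\bigr).
\end{equation}
\end{lemma}

\begin{proof}
If $F(0)=0$, then
$\av{F(w_i)}=\sqrt2\,\omega\int_{\mathbb R^2}F(\sigma c_i\psi)$, which is linear
in $\omega$. Also $z=\frac12w^2+O(w^4)$. So the left side of \eqref{mom} is
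$\Theta_\sigma\mathbf C(\sigma,\chi)\,\omega$, where the $10\times24$ matrix
$\mathbf C$ is smooth up to $\sigma=0$. At $\sigma=0$ its columns are
\[
\sqrt2\,\bigl(c_i^2\,k_i\otimes k_i,\ I_3P_3c_i^3\,k_i,\ I_4P_4c_i^4\bigr),
\qquad P_m=\sum_j\chi_j^m .
\]
Here $P_3,P_4\in[1/m_*,1]$. Differences of the columns for $\pm k$ span the
middle block. Their sums, for the two values of $c_i$, span the other blocks.
Thus $\mathbf C$ has rank ten for small $\sigma$.

Give the weight $\omega'$ to the types with $c_i=1$, and $\omega''$ to the
others. The equation $\mathbf C(0,\chi)\omega=(\varepsilon I,0,\kappa)$ becomes
\[
\omega'+c_*^2\omega''=\frac{\varepsilon}{4\sqrt2},\qquad
\omega'+c_*^4\omega''=\frac2{P_4}\cdot\frac{\varepsilon}{4\sqrt2}.
\]
Since $1<2\le2/P_4\le2m_*<c_*^2$, it has a solution $\omega^0(\chi)$ with entries
in a compact subset of $(0,\varepsilon)$. Put
\[
\omega=\omega^0+\mathbf C^\top(\mathbf C\mathbf C^\top)^{-1}
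\bigl((\varepsilon I,0,\kappa)+X-\mathbf C\omega^0\bigr).
\]
The added term is $O(\sigma+|X|)$.
\end{proof}

\section{From subsolutions to solutions}

We now show that an approximate solution with a small positive velocity
dispersion can be turned into an exact one. The functions $W,n,f$ are given
throughout and are never changed.

\subsection{Subsolutions}

For $d\ge0$ define
\begin{equation}\label{sb}
\sigma(d)=\Bigl(\frac{e^d-1}{4\varepsilon}\Bigr)^{1/2},\qquad
\beta(d)=1+\tfrac32\varepsilon\sigma(d)^2-\tfrac18\kappa\sigma(d)^4 .
\end{equation}
For small $\delta_0>0$ put $\delta_{q+1}=\delta_q^2$, and
\[
d_q(t)=\min(t,\delta_q)-\min(t,\delta_{q+1}),\quad
A_q=e^{\min(t,\delta_q)},\quad B_q=\prod_{m\ge q}\beta(d_m).
\]
Then
\begin{equation}\label{AB}
A_q=e^{d_q}A_{q+1},\qquad B_q=\beta(d_q)B_{q+1}.
\end{equation}
The functions $A_q,B_q$ are Lipschitz, uniformly in $q$ and $\delta_0$, because
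only one $d_m$ varies at any given time. They tend uniformly to $1$ as
$q\to\infty$, and they equal $A_0,B_0$ for $t\le\delta_q$.

We represent the particle current $J$ by the 3-form
$\bJ=J\lrcorner\,\vol_g$. The condition $\nabla\cdot J=0$ then reads $d\bJ=0$,
and does not involve $g$. For $J$ future timelike, put $v=J/|J|$ and define the
\emph{defect}
\begin{equation}\label{defect}
E_q(g,\bJ)=\Bigl(W^{-1}\Ric[g]^\circ-A_q(v\otimes v)^\circ,\ \ n^{-1}|J|-B_q\Bigr).
\end{equation}

Fix a smooth metric $g_*$ and a bound $\cB$. A \emph{subsolution} on $M_T$, with
$T\le\delta_0$, is a collection $(g_0,\bJ_0,W,n,f)$ such that
$g_0-g_*\in C_0^{2,1/2}$, the vector $J_0$ is future timelike, and
\begin{equation}\label{sub1}
\|g_0\|_{2,1/2},\ \|\bJ_0\|_{1/2},\ \|W\|_{1/2},\ \|n\|_{1/2},\ \|f\|_{1/2}\le\cB,
\qquad W,n\ge1/\cB,
\end{equation}
\begin{equation}\label{sub2}
R[g_0]=f,\qquad |E_0(g_0,\bJ_0)|\le t^3 .
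\end{equation}

\begin{proposition}
Let $\delta_0$ be sufficiently small, depending on $g_*$ and $\cB$. There is a
nonanticipating construction that assigns to each subsolution a metric
$g\in g_*+C_0^{2,\alpha}$ and a future unit vector field $u\in C^\alpha$, with
norms bounded in terms of $g_*$ and $\cB$, such that
\[
\Ric[g]^\circ=W(u\otimes u)^\circ,\qquad R[g]=f .
\]
The form $\bJ=nu\lrcorner\,\vol_g$ satisfies $d\bJ=d\bJ_0$, and $\bJ=\bJ_0$ on
$\Sigma$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{The inductive hypotheses}

We construct $(g_q,\bJ_q)$ with $g_q-g_*\in C_0^{2,1/2}$ and the following
properties.
\begin{itemize}
\item[(H1)] $R[g_q]=f$, $d\bJ_q=d\bJ_0$, and $(g_q,\bJ_q)=(g_0,\bJ_0)$ for
$t\le\delta_q$.
\item[(H2)] $|E_q(g_q,\bJ_q)|\le\delta_q^{5/2}$ for $t\ge\delta_q$.
\item[(H3)] $\|g_q\|_{2,1/2}+\|\bJ_q\|_{1/2}\le\delta_q^{-9}$.
\item[(H4)] $\|g_q-g_{q-1}\|_{2,\alpha}+\|\bJ_q-\bJ_{q-1}\|_\alpha\le\delta_{q-1}^{1/20}$
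for $q\ge1$.
\end{itemize}
They hold for $q=0$ if $\delta_0$ is small. By \eqref{small} and \eqref{interp},
we may also assume $\|g_0-g_*\|_{2,\alpha}\le\frac12$. Then (H4) keeps
$\|g_q-g_*\|_{2,\alpha}\le\frac34$, and keeps $J_q$ in a compact set of future
timelike vectors. Consequently all constants below depend only on $g_*$ and
$\cB$. They are absorbed at the end by taking $\delta_0$ small.

Assume the hypotheses up to $q$. Write $g,\bJ,E,\delta$ for the objects with
index $q$, and $A',B'$ for $A_{q+1},B_{q+1}$. Put
\begin{equation}\label{par}
\eta=\delta^6,\qquad r=\delta^{30},\qquad\lambda=\delta^{-71/2},
\end{equation}
so that
\begin{equation}\label{par2}
\delta^{-9}r^{1/2}=\eta,\qquad \frac{\delta^{1/2}}{\lambda r}=\eta,\qquad
\lambda r\eta=\delta^{1/2}.
\end{equation}
Nothing will be changed for $t\le\delta^2$. We work on $t\ge\delta^2$, with
patches of size $r$. Their base points lie in $M_T$.

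A closed orientable 3-manifold is parallelizable. Fix a global frame on
$\Sigma$, project it to $v^\perp$, and orthonormalize. This gives a
$g$-orthonormal frame $e_0=v,e_1,e_2,e_3$, with dual coframe $\xi^0,\dots,\xi^3$.
By (H3) and \eqref{par2}, the frame, the defect, and the functions $W,n,A',B'$
vary by $O(\eta)$ over distances $O(r)$. A subscript $j$ will denote the value
at $x_j$, extended with constant components in the chart of the patch.

\subsection{The choice of amplitudes}

The required means of $u\otimes u$ and $u$ are $S$ and $Uv$, where
\begin{equation}\label{SU}
S=\frac{\Ric[g]^\circ}{WA'}-\frac14g,\qquad U=\frac{|J|}{nB'} .
\end{equation}
Since $\tr S=-1$, the frame components satisfy $S^{00}=1+\sum_aS^{aa}$. Here and
below $a,b=1,2,3$. Put $\sigma=\sigma(d_q(t))$. If $E=0$, then \eqref{sb} and
\eqref{AB} give $S=e^{d_q}v\otimes v+\varepsilon\sigma^2g$ and $U=\beta(d_q)$.
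In general, therefore,
\begin{equation}\label{target}
\bigl(S^{ab},\ 2S^{0a},\ 4(S^{00}-2U+1)\bigr)
=(\varepsilon\sigma^2I,0,\kappa\sigma^4)+\tilde E ,
\end{equation}
where $\tilde E$ is linear in $E$ with bounded coefficients.

We replace $\sigma$ and $\tilde E$ by the smooth functions
\[
\sigma^\flat=\sum_j\chi_j^2\,\sigma(d_q(t_j)),\qquad
E^\flat=\sum_{j:\,t_j\ge2\delta^2}\chi_j^2\,\tilde E(x_j).
\]
The function $\sigma^\flat$ vanishes for $t\le\delta^2$, and
$|\partial^m\sigma^\flat|\le C_m\delta^{1/2}r^{-m}$. Since $\sigma^2$ is
Lipschitz in $t$, we have $(\sigma^\flat)^2=\sigma^2+O(r)$. At the omitted base
points, (H1) and \eqref{sub2} give $|E|\le(2\delta^2)^3=8\eta$. Hence
$E^\flat=\tilde E+O(\eta)$.

Suppose that $t_j\ge2\delta^2$, and put $\tau_j=\min(t_j,\delta)$. By (H1), (H2)
and \eqref{sub2}, $|E(x_j)|\le\tau_j^{5/2}$. Also
$\tau_j/2\le d_q(t_j)\le\tau_j$. As $r\ll\delta^2$, on this patch $\sigma^\flat$
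is comparable to $\tau_j^{1/2}$, and
$|\partial^m\sigma^\flat|\le C_m\sigma^\flat r^{-m}$. It follows that
$X=\Theta_{\sigma^\flat}^{-1}E^\flat$, taken to be zero where $E^\flat=0$, is
smooth and satisfies $|\partial^mX|\le C_m\delta^{1/2}r^{-m}$.

Apply Lemma \ref{L2} at each point to $\sigma^\flat$, $(\chi_j)$ and $X$. The
resulting weights satisfy $|\partial^m\omega_i|\le C_mr^{-m}$. Put
\[
w_{ij}(x,Y)=w_i\bigl(Y;\sigma^\flat(x)\chi_j(x),\omega_i(x)\bigr).
\]
Then
\begin{equation}\label{wb}
|\partial_x^m\partial_Y^{m'}w_{ij}|\le C_{m,m'}\delta^{1/2}r^{-m},
\end{equation}
\begin{equation}\label{match}
\sum_{i,j}\mathbf m(w_{ij},k_i)=\bigl(S^{ab},\,2S^{0a},\,4(S^{00}-2U+1)\bigr)+O(\eta).
\end{equation}

\subsection{The separation of tubes}

In the chart of the $j$th patch, define phases with values in $\mathbb T^3$ by
\[
Y^a_{ij}(x)=\lambda\,\xi^a_j(x-x_j)+Y^a_{ij}(x_j).
\]
The shifts $Y_{ij}(x_j)$ are still to be chosen. Order the pairs $(i,j)$ first
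by $t_j$ and then in any fixed way. Choose the shifts in this order so that
\begin{equation}\label{shift}
{\rm dist}\bigl(Y_{ij}(x_j)-Y_{i'j'}(x_j),\ \ell_{k_i}-\ell_{k_{i'}}\bigr)>3\sqrt\varepsilon
\end{equation}
for every earlier pair $(i',j')$ whose patch meets the $j$th. There are at most
$24m_*$ conditions, so by \eqref{eps} the permitted shifts form a nonempty open
set. Take the first permitted point of a fixed dense sequence in $\mathbb T^3$.

Near the patch, both $dY^a_{ij}$ and $dY^a_{i'j'}$ equal
$\lambda(\xi^a+O(\eta))$. So on the patch $Y_{ij}-Y_{i'j'}$ differs from its
value at $x_j$ by at most $C\lambda r\eta=C\delta^{1/2}<\sqrt\varepsilon$. Each
tube has radius at most $\sqrt\varepsilon$. By \eqref{shift}, \emph{at each
point $x$ at most one of the numbers $w_{ij}(x,Y_{ij}(x))$ is nonzero.}

\subsection{The perturbation of the metric and the current}

In the chart of the $j$th patch, put
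\begin{align*}
u_{ij}(x,Y)&=\sqrt{1+w_{ij}^2}\;e_{0,j}+w_{ij}\,k_i^ae_{a,j},\\
D_{ij}&=W_jA'_j\bigl(u_{ij}\otimes u_{ij}-\av{u_{ij}\otimes u_{ij}}\bigr),\\
F_{ij}&=\sqrt{|\det g_j|}\;n_jB'_j\bigl(u_{ij}-\av{u_{ij}}\bigr),
\end{align*}
with indices moved by $g_j$. The fields $D_{ij},F_{ij}$ have mean zero in $Y$,
vanish where $\sigma^\flat\chi_j=0$, and obey the bounds \eqref{wb}. The vector
$u_{ij}$ is $g_j$-unit and is constant along $k_i$ in $Y$. Hence
\begin{equation}\label{TT}
g_j^{\mu\nu}D_{ij\,\mu\nu}=0,\qquad
e_{a,j}^\mu\,\partial_{Y^a}D_{ij\,\mu\nu}=0,\qquad
\xi^a_{j\,\mu}\,\partial_{Y^a}F^\mu_{ij}=0 .
\end{equation}
Let $\Delta^{-1}$ be the inverse Laplacian on functions of mean zero on
$\mathbb T^3$. It preserves these identities, bounds, and supports in $x$.
Define
\begin{align}
h&=-2\lambda^{-2}\sum_{i,j}(\Delta^{-1}D_{ij})(x,Y_{ij}(x)),\label{h}\\
\Omega_{ij}^{\mu\nu}&=\lambda^{-1}\bigl(e_{a,j}^\nu\,\partial_{Y^a}\Delta^{-1}F^\mu_{ij}
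-e_{a,j}^\mu\,\partial_{Y^a}\Delta^{-1}F^\nu_{ij}\bigr)(x,Y_{ij}(x)).\label{Om}
\end{align}
Put $\tilde g=g+h$. In a chart, $\bJ$ corresponds to the vector density
$\sqrt{|\det g|}\,J^\mu$. Define $\bJ_{q+1}$ by adding to it the densities
$\partial_\nu\Omega^{\mu\nu}_{ij}$. Since $\Omega_{ij}$ is antisymmetric, this
adds an exact form. As $r^{-1}\le\lambda$,
\begin{equation}\label{hb}
\|h\|_{C^m}\le C_m\delta^{1/2}\lambda^{m-2},\qquad
\|\bJ_{q+1}-\bJ\|_{C^m}\le C_m\delta^{1/2}\lambda^m .
\end{equation}

The metric $g$ is bounded in $C^2$, so
\begin{multline*}
\Ric[\tilde g]_{\mu\nu}=\Ric[g]_{\mu\nu}+\tfrac12g^{\mu'\nu'}\bigl(
\partial_{\mu'}\partial_\mu h_{\nu\nu'}+\partial_{\mu'}\partial_\nu h_{\mu\nu'}\\
-\partial_{\mu'}\partial_{\nu'}h_{\mu\nu}-\partial_\mu\partial_\nu h_{\mu'\nu'}\bigr)
+O(\|h\|_{C^1}).
\end{multline*}
The linear term changes by $O(\|h\|_{C^1})=O(\eta)$ under a change of chart, so
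each summand of $h$ may be treated in its own chart. Replacing $g$ by $g_j$
costs $O(r)$. A term in which some derivative falls on the slow variable $x$
costs $O(\delta^{1/2}/\lambda r)=O(\eta)$. In what remains, the first, second
and fourth terms vanish by \eqref{TT}. The third gives $D_{ij}$, because
$g_j(\xi_j^a,\xi_j^b)=\delta^{ab}$. In the same way,
$\partial_\nu\Omega_{ij}^{\mu\nu}=F^\mu_{ij}+O(\eta)$. Writing $\tilde J$ for the
vector associated with $\bJ_{q+1}$ by $\tilde g$, we obtain
\begin{equation}\label{new}
\begin{aligned}
\Ric[\tilde g]&=\Ric[g]+WA'\sum_{i,j}\bigl(u_{ij}\otimes u_{ij}-\av{u_{ij}\otimes u_{ij}}\bigr)+O(\eta),\\
\tilde J&=J+nB'\sum_{i,j}\bigl(u_{ij}-\av{u_{ij}}\bigr)+O(\eta).
\end{aligned}
\end{equation}
Here the unaveraged terms are evaluated at $Y=Y_{ij}(x)$. At a further cost
$O(\eta)$, we replace the frozen frame in $u_{ij}$ by the frame at $x$.

Let $u^\sharp(x)$ be $u_{ij}$ for the pair with $w_{ij}(x,Y_{ij}(x))\ne0$, and
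$v(x)$ if there is no such pair. It is a future $g$-unit vector. By the
separation of the tubes,
\[
\sum(u_{ij}\otimes u_{ij}-v\otimes v)=u^\sharp\otimes u^\sharp-v\otimes v,\qquad
\sum(u_{ij}-v)=u^\sharp-v .
\]
For the means we use \eqref{match}, $\av{w_{ij}}=0$ and $2z=w^2-z^2$. Up to
$O(\eta)$,
\begin{gather*}
\sum\av{w_{ij}^2}k_i^ak_i^b=S^{ab},\qquad
\sum\av{(1+z_{ij})w_{ij}}k_i^a=S^{0a},\qquad
\sum\av{w_{ij}^2}=S^{00}-1,\\
\sum\av{z_{ij}}=\tfrac12\bigl[(S^{00}-1)-(S^{00}-2U+1)\bigr]=U-1 .
\end{gather*}
That is,
\[
\sum\bigl(\av{u_{ij}\otimes u_{ij}}-v\otimes v\bigr)=S-v\otimes v+O(\eta),\qquad
\sum\bigl(\av{u_{ij}}-v\bigr)=(U-1)v+O(\eta).
\]
Insert these formulas in \eqref{new}, and use \eqref{SU} and $R[g]=f$. The
result is
\begin{equation}\label{new2}
\Ric[\tilde g]=WA'(u^\sharp\otimes u^\sharp)^\circ+\tfrac14fg+O(\eta),\qquad
\tilde J=nB'u^\sharp+O(\eta).
\end{equation}
Hence, for $t\ge\delta^2$,
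\begin{equation}\label{new3}
R[\tilde g]-f=O(\eta),\qquad E_{q+1}(\tilde g,\bJ_{q+1})=O(\eta).
\end{equation}

\subsection{The completion of the step and the limit}

For $t\le\delta^2$ we have $\tilde g=g$, so $R[\tilde g]=f$ there. By (H3) and
\eqref{hb},
\[
\|\tilde g\|_{2,1/2}+\|\bJ_{q+1}\|_{1/2}\le C(\delta^{-9}+\delta^{1/2}\lambda^{1/2})
\le C\delta^{-69/4},
\]
\[
\|h\|_{2,\alpha}+\|\bJ_{q+1}-\bJ\|_\alpha\le C\delta^{1/2}\lambda^\alpha=C\delta^{9/160}.
\]
From \eqref{interp} and \eqref{new3},
\[
\|f-R[\tilde g]\|_\alpha\le C(\delta^6)^{39/40}(\delta^{-69/4})^{1/40}\le C\delta^{27/5}.
\]
Lemma \ref{L1} applies, and we put $g_{q+1}=\Pi(\tilde g,f)$. Then (H1) holds
for $q+1$. The correction is $O(\delta^{27/5})$ in $C^{2,\alpha}$ by
\eqref{pi1}. Together with \eqref{pi2}, this reduces (H2), (H3) and (H4) to
\[
C\delta^{27/5}\le\delta^5,\qquad C\delta^{-69/4}\le\delta^{-18},\qquad
C\delta^{9/160}\le\delta^{1/20}.
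\]
All three hold for small $\delta_0$.

By (H4), $(g_q,\bJ_q)$ converges in $C^{2,\alpha}\times C^\alpha$ to a pair
$(g,\bJ)$, with the stated bounds. Since $A_q,B_q\to1$, (H2) gives $|J|=n$ and
$\Ric[g]^\circ=W(u\otimes u)^\circ$, where $u=J/n$. This holds for $t>0$, and by
continuity for $t=0$. The other identities follow from (H1).

Finally, the perturbation at time $t$ uses only values at base points with
$t_j<t$. Each shift depends only on base points no later than its own. The
parameters do not depend on the subsolution or on $T$, and $\Pi$ is
nonanticipating. So the whole construction is nonanticipating. \qed

\section{The existence of nondiffeomorphic solutions}

It remains to supply subsolutions. We first start from smooth data, and then use
a later slice of the resulting solution as a new initial surface.

\subsection{Smooth data and a sign condition}

Let $(\hat g,\hat u,\hat\rho,\hat p)$ be a smooth solution on a slab. Let $N$ be
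the future unit normal of its slices and $\Gamma=-\hat g(\hat u,N)\ge1$. For
$C^1$ functions $\rho,p$ equal to $\hat\rho,\hat p$ on $\Sigma$, put
\begin{equation}\label{Psi}
\Psi=\Gamma^2N(\rho-\hat\rho)-(\Gamma^2-1)N(p-\hat p)\quad\text{on }\Sigma .
\end{equation}

\begin{theorem}\label{T1}
{\rm(a)} If $\rho,p$ are smooth and $\Psi<0$ everywhere, then on some slab there
is a solution $(g,u,\rho,p)$ with $g\in C^{2,\alpha}$ and $u\in C^\alpha$ that
has the same Cauchy data as the smooth solution.

{\rm(b)} If any solution $(g,u,\rho,p)$ has these Cauchy data, then $\Psi\le0$.
\end{theorem}

The solutions in (a) are not asserted to be admissible.

\begin{proof}
Write $N=\Gamma\hat u+\sqrt{\Gamma^2-1}\,e$, with $e$ a unit vector orthogonal
to $\hat u$. Put
\[
\zeta=2\Gamma\hat u-N=\Gamma\hat u-\sqrt{\Gamma^2-1}\,e .
\]
Then $\hat g(N,\zeta)=1-2\Gamma^2$. For a unit vector
$u'=\sqrt{1+|w|^2}\,\hat u+w$, with $w\perp\hat u$,
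\begin{equation}\label{conv}
(u'\otimes u')(N,\zeta)=\Gamma^2(1+|w|^2)-(\Gamma^2-1)\hat g(w,e)^2\ge\Gamma^2 .
\end{equation}
In particular,
\begin{equation}\label{lin}
(w\otimes\hat u+\hat u\otimes w)(N,\zeta)=0,\qquad
(\hat u\otimes\hat u)^\circ(N,\zeta)=\tfrac14(2\Gamma^2+1).
\end{equation}

(a) For a metric $g$, a unit vector field $v$ and a function $A$, put
\[
\cE=G[g]+\Lambda g-WA(v\otimes v)^\circ-(p-\tfrac14W)g .
\]
For $(g,v,A)=(\hat g,\hat u,1)$ we have $\cE=O(t)$. Suppose that $\cE=O(t^m)$
with $m\ge1$. Add $t^{m+2}H$ to $g$, add $t^mw$ to $v$, add $t^mA_{(m)}$ to $A$,
and renormalize $v$. Here $H(N,\cdot)=0$ and $w\perp\hat u$ on $\Sigma$. The
coefficient of $t^m$ in $\cE$ changes by
\[
\tfrac12(m+2)(m+1)(Nt)^2\bigl(H-(\tr H)\gamma\bigr)
-W\bigl(A_{(m)}(\hat u\otimes\hat u)^\circ+w\otimes\hat u+\hat u\otimes w\bigr),
\]
where $\gamma=\hat g+N\otimes N$ is the metric of $\Sigma$. The first term runs
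through all symmetric tensors that annihilate $N$. The contraction of the second
term with $N$ is an injective function of $(A_{(m)},w)$: evaluation on $\zeta$
determines $A_{(m)}$ by \eqref{lin}, and $\hat g(w,N)\hat u-\Gamma w$ then
determines $w$. Counting dimensions, we see that the change can be any symmetric
tensor. So we can achieve $\cE=O(t^{m+1})$.

Four steps give smooth $(g_*,v_*,A)$ with $\cE=O(t^5)$ and
$g_*-\hat g=O(t^3)$, and with $v_*=\hat u$ and $A=1$ on $\Sigma$. Evaluating the
first step on $(N,\zeta)$ gives
\[
\tfrac14W(2\Gamma^2+1)\,N(A)=-\Psi>0 .
\]
Thus $\log A$ has spacelike level sets near $\Sigma$ and increases to the
future. We take it as the new time coordinate, again called $t$, and keep the
spatial coordinates. Then $A=e^t$, and $\cE=O(t^5)$ says that
\[
\Ric[g_*]^\circ=We^t(v_*\otimes v_*)^\circ+O(t^5),\qquad R[g_*]=f+O(t^5).
\]

Let $n$ be any smooth positive function. On a short slab put
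\begin{equation}\label{start}
g_0=\Pi(g_*,f),\qquad \bJ_0=nB_0\,v_*\lrcorner\,\vol_{g_*}.
\end{equation}
These satisfy \eqref{sub1} with a bound $\cB$ independent of $\delta_0$. Fix
$\cB$, and then $\delta_0$. On $M_\tau$ we have
$\|f-R[g_*]\|_\alpha\le C\tau^4$. Since $\Pi$ is nonanticipating, \eqref{pi1}
gives $\|g_0-g_*\|_{C^2(M_\tau)}\le C\tau^4$. Hence, on a sufficiently short
slab $M_{T_0}$,
\begin{equation}\label{half}
|E_0(g_0,\bJ_0)|\le Ct^4\le\tfrac12t^3 .
\end{equation}
The Proposition gives a solution of \eqref{ein2}. On $\Sigma$, its metric agrees
with $\hat g$ to second order, and $u=v_*=\hat u$.

(b) The argument is a version of the relative entropy method \cite{Daf}, and
uses the original time coordinate. Let $\varphi\ge0$ be a smooth function on
$\Sigma$. Test the Euler equations of both solutions against $\varphi\zeta$ on
$M_t$. The two volume integrands are continuous and agree on $\Sigma$, so the
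volume integrals differ by $o(t)$. The fluxes through $\Sigma$ agree. Since
$g-\hat g=O(t^2)$, we may use the normal and the area element of $\hat g$ in
both fluxes through $\{t\}\times\Sigma$. Thus
\[
\int_{\{t\}\times\Sigma}\varphi\,(\cT-\hat\cT)(N,\zeta)=o(t).
\]
By \eqref{conv}, $\cT(N,\zeta)\ge\Gamma^2\rho-(\Gamma^2-1)p-O(t^2)$, while
$\hat\cT(N,\zeta)=\Gamma^2\hat\rho-(\Gamma^2-1)\hat p$. Dividing by $t$ and
letting $t\to0$, we get $\int_\Sigma\varphi\Psi/(Nt)\le0$. As $\varphi$ is
arbitrary, $\Psi\le0$.
\end{proof}

\subsection{Free continuation with conserved particle number}

Take any smooth $\rho,p$ with $\Psi<0$ and any smooth $n>0$. Use the solution
and the time coordinate constructed in Theorem \ref{T1}(a), with $\cB$ chosen
large enough, as specified in the next proof. Let $\mathcal D_\tau$ be the
Cauchy data of this solution, including $n$, on the slice $t=\tau$. As
$\tau\to0$, the data $\mathcal D_\tau$ tend to those of the smooth solution.
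The convergence is in $C^2$ for the induced metric, in $C^1$ for the second
fundamental form, in $C^0$ for the velocity, and in $C^\infty$ for the scalars.

\begin{theorem}\label{T2}
For every $\tau\in(0,T_0)$ and every $L$ there is $T>0$ with the following
property. Let $\rho',p',n'$ be any functions on $[\tau,\tau+T]\times\Sigma$ that
have Lipschitz constants at most $L$ and equal $\rho,p,n$ at $t=\tau$. Then on
this slab there is a solution $(g',u',\rho',p')$ with Cauchy data
$\mathcal D_\tau$ such that
\[
g'\in C^{2,\alpha},\qquad u'\in C^\alpha,\qquad \nabla\cdot(n'u')=0,\qquad
R[g']=\rho'-3p'+4\Lambda .
\]
\end{theorem}

\begin{proof}
Extend $\rho',p',n'$ by $\rho,p,n$ for $t\le\tau$, and form $W'$ and $f'$. On
$M_{\tau+T}$, the triple $(W',n',f')$ differs from $(W,n,f)$ by at most
$C(1+L)T^{1/2}$ in $C^{1/2}$. We may assume that $\|f-R[g_*]\|_\alpha\le\frac12$
on $M_{T_0}$. For small $T$, the metric $g_0'=\Pi(g_*,f')$ is then defined, and
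it equals $g_0$ for $t\le\tau$.

Write $\bJ_0=\mathbf j(t)+dt\wedge\mathbf i(t)$, where $\mathbf j(t)$ is a
3-form and $\mathbf i(t)$ a 2-form on $\Sigma$. Both are smooth for each $t$, by
\eqref{start}. Put $\bJ_0'=\bJ_0$ for $t\le\tau$, and
\[
\bJ'_0=\mathbf j(\tau)+(t-\tau)\,d_\Sigma\mathbf i(\tau)+dt\wedge\mathbf i(\tau)
\qquad(t\ge\tau).
\]
This form is Lipschitz, and it is closed for $t>\tau$.

Once $T$ is small in terms of $L$, the new collection satisfies \eqref{sub1}
with a bound independent of $\delta_0,\tau,L$. For $g_0'$ this follows from
\eqref{pi2}. We take the constant $\cB$ after \eqref{start} to exceed that bound
too. For small $T$ the vector $J_0'$ is timelike, and the new defect is bounded
in $C^{1/2}$. It equals the old defect for $t\le\tau$. By \eqref{half}, for
$t\ge\tau$ it is at most
\[
\tfrac12\tau^3+CT^{1/2}\le t^3
\]
if $T$ is small. So the new collection is a subsolution on $M_{\tau+T}$.

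The Proposition gives $(g',u')$. The two subsolutions agree on $M_\tau$, so the
two solutions agree there. In particular, $(g',u')$ has the data
$\mathcal D_\tau$. For $t>\tau$ we have
$d(n'u'\lrcorner\,\vol_{g'})=d\bJ_0'=0$.
\end{proof}

\subsection{Nondiffeomorphic admissible solutions}

\begin{theorem}\label{T3}
Let a smooth solution on a slab obey a causal equation of state, with scalars
$\hat n,\hat s$. Arbitrarily near its Cauchy data, in the sense of
Section {\rm4.2}, there are data $\mathcal D$ that obey the same equation of
state and have the following properties. Write $n_0,s_0,u_0$ for the fluid part
of $\mathcal D$. If $\hat s$ is constant, then so is $s_0$.

Let $s$ be any $C^1$ extension of $s_0$ that either is constant or satisfies
$u_0(s)>0$.
\begin{itemize}
\item[\rm(i)] For every Lipschitz extension $n$ of $n_0$, there is on some slab
an admissible solution with data $\mathcal D$ and scalars $n,s$, with
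$g\in C^{2,\alpha}$ and $u\in C^\alpha$. If $s$ is constant, it conserves
entropy.
\item[\rm(ii)] If $3\partial_np\ne\partial_n\rho$ everywhere on the data, then
every Lipschitz function $f$ with initial value $\rho-3p+4\Lambda$ is the scalar
curvature of such a solution on some slab.
\item[\rm(iii)] There is a continuum of such solutions on one slab, no two of
which are diffeomorphic. Moreover, no two of them have neighborhoods of the
initial slice that are isometric by a map fixing that slice pointwise.
\end{itemize}
\end{theorem}

\begin{proof}
In Theorem \ref{T1}, use the functions $\rho,p$ given by the equation of state
at $(\hat n-t,\hat s)$. By \eqref{eos},
\[
\Psi=-(Nt)\bigl[\Gamma^2\partial_n\rho-(\Gamma^2-1)\partial_np\bigr]
\le-(Nt)\,\partial_n\rho<0 .
\]
Use $\hat n-t$ as the particle density in \eqref{start}. Let
$\mathcal D=\mathcal D_\tau$ with $\tau$ small, and shift time so that these
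data lie at $t=0$.

(i) Apply Theorem \ref{T2} to $\rho(n,s)$, $p(n,s)$ and $n$. Since $nu$ is
continuous and divergence free and $s$ is $C^1$, we have
$\nabla\cdot(nsu)=n\,u(s)$. This is zero if $s$ is constant. Otherwise it is
positive for a short time, by continuity.

(ii) By the implicit function theorem, the equation
$\rho(n,s)-3p(n,s)+4\Lambda=f$ defines a Lipschitz extension $n$ of $n_0$ near
the initial slice. Apply (i).

(iii) Take $n_c=n_0+ct$ with $c\in[c_1,c_1+1]$. Choose $c_1$ so large that
$\rho_c=\rho(n_c,s)$ satisfies $\partial_t\rho_c>0$ near $t=0$. The Lipschitz
constants are bounded, and so are the $C^\alpha$ norms of the velocities. Hence
(i) applies on a common slab $M_T$, on which $\partial_t\rho_c>0$. The maximum
of $\rho_c$ is attained at $t=T$, and it is strictly increasing in $c$. So
\eqref{inv1} fails for any two values of $c$. The derivative $N\rho_c$ on the
initial slice is also strictly increasing in $c$, so \eqref{inv2} fails as well.
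\end{proof}

For radiation, $R=4\Lambda$ for every solution, and it is the density that
separates the solutions in (iii). In all cases, (iii) shows that no single
development of $\mathcal D$ contains all the others. Thus the uniqueness theorem
of Choquet-Bruhat and Geroch has no analogue for admissible perfect fluid
solutions with $C^{2,\alpha}$ metrics.

\end{document}
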